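\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bs}{\backslash}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Gelfand-Tsetlin formulas for $p$-adic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

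\begin{document}
\begin{abstract}
We construct every infinite dimensional irreducible unitary representation of $\GL_n(F)$, where $F$ is a $p$-adic field, by explicit formulas in the $\gamma$-factors of its parameter. The same formulas define unitary representations of all split simply laced groups. They give a new model of the minimal representations of $E_6$, $E_7$ and $E_8$, and branching laws to subgroups such as $\SL_9\subset E_8$.
\end{abstract}

\maketitle

\section{Introduction}

A multiplicity free branching law is the first half of a construction. For compact unitary groups the second half is due to Gelfand and Tsetlin: restriction along the chain $U(1)\subset\cdots\subset U(n)$ produces a basis, and the generators act on this basis by explicit formulas in the highest weight. Let $F$ be a $p$-adic field and $G_n=\GL_n(F)$. Here the first half is by now well understood. The restriction from $G_n$ to $G_{n-1}$ is multiplicity free \cite{AGRS}, higher extensions between generic representations vanish by a theorem of Chan and Savin \cite{CS}, and the irreducible quotients were determined by Chan \cite{Ch}. For unitary representations the spectral decomposition follows from the work of Bernstein \cite{Be}. But restriction forgets a great deal. For example, it is shown in \cite{CS} that all essentially square integrable representations of $G_n$ become isomorphic. In this paper we supply the second half, that is, we compute the action of the whole group. The resulting formulas turn out to work well beyond type $A$.

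\smallskip

Let $\cT_k$ be the tempered dual of $G_k$, with the Plancherel measure $\mu$, and let $L_k=L^2(\cT_k,\mu)$. Write $\omega_\sigma$ for the central character of $\sigma$, and put
\[
\gamma(\pi,\sigma)=\gamma(\tfrac12,\pi\times\sigma^\vee,\psi).
\]
For $u\in F^\times$ consider the operator
\begin{equation}\label{E:kernel}
X(u)\varphi(\sigma)=\lim_{s\to0^+}\int_{\cT_k}\frac{\omega_\sigma((-1)^ku)}{\omega_{\sigma'}(-u)}\cdot\frac{\varphi(\sigma')\,d\mu(\sigma')}{\gamma(s,\sigma'\times\sigma^\vee,\psi)},
\end{equation}
and let $Y(u)$ be the conjugate of $X((-1)^ku)$ by the involution $\sigma\mapsto\sigma^\vee$. We shall see that $X$ and $Y$ are unitary representations of the additive group $F$ on $L_k$.

Now let $Q$ be a simply laced Dynkin diagram, finite or affine, with oriented edges. Attach to each vertex $i$ a positive integer $v_i$, so that the numbers $w_i=2v_i-\sum_{j\sim i}v_j$ are non-negative, and an irreducible generic unitary representation $\pi_i$ of $G_{w_i}$. Let $H=\bigotimes_iL_{v_i}$. This is a space of functions of variables $\sigma_i\in\cT_{v_i}$, which play the role of the rows of a Gelfand-Tsetlin pattern. Let $X_i$ and $Y_i$ act on the variable $\sigma_i$, and put
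\begin{equation}\label{E:GT}
\begin{aligned}
x_i(u)&=A_i\,X_i(u)\,A_i^{-1},& A_i&=\prod_{i\to j}\gamma(\sigma_j,\sigma_i),\\
y_i(u)&=B_i^{-1}\,Y_i(u)\,B_i,& B_i&=\gamma(\pi_i,\sigma_i)\prod_{j\to i}\gamma(\sigma_j,\sigma_i).
\end{aligned}
\end{equation}
Our first main result (Theorem \ref{T:quiver}) says that these operators are the simple root subgroups in a unitary representation $R$ of the split simply connected group over $F$ with diagram $Q$.

By the local Langlands correspondence \cite{HT}, \cite{He}, $\cT_k$ is the set of bounded $k$-dimensional Langlands parameters, $\omega_\sigma$ is the determinant, and the $\gamma$-factors are Artin factors. The measure $\mu$ is given by the adjoint $\gamma$-factor \cite[\S2.13]{BP}. Thus $R$ is written entirely in terms of Galois data, with no restriction on $p$ or on ramification. (The proof that it is a representation uses the correspondence, so we do not obtain a new proof of the latter.)

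\smallskip

The second main result (Theorem \ref{T:GL}) identifies $R$ when $Q$ is of type $A_{n-1}$ and $v_1=1$. It is the product of Speh representations
\[
\Sp(\pi_1,n-1)\times\Sp(\pi_2,n-2)\times\cdots\times\Sp(\pi_{n-1},1).
\]
Every irreducible unitary representation of $G_n$, other than a character, has this form. So \eqref{E:GT} constructs the unitary dual of $G_n$ from the parameters. The case $n=2$ is classical. Here $L_1\cong L^2(F^\times)$ by the Mellin transform, $X(u)$ and $Y(u)$ become multiplication by $\psi(ut)$ and $\psi(-u/t)$, and \eqref{E:GT} is the Kirillov model as described by Jacquet and Langlands \cite{JL}. In general, as in \cite{CS}, the point is to play the mirabolic subgroup against its transpose. As a consequence we obtain a converse theorem of existence type (Theorem \ref{T:converse}): a function on $\cT_{n-1}$ is the $\gamma$-factor of a generic unitary representation of $G_n$, up to a constant, if and only if it satisfies one explicit relation. For $n=2$ a characterization of this kind was found by G\'erardin and Li \cite{GL}.

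\smallskip

The third main result (Theorem \ref{T:minimal}) concerns the groups $E_6$, $E_7$ and $E_8$. If the $v_i$ are the coefficients of the highest root, then $R$ is the minimal representation $\Pi_{\min}$ of Kazhdan and Savin \cite{KS}. In this model every vertex of the affine diagram gives a branching law (Theorem \ref{T:branching}). For example, for $E_8$,
\[
\Pi_{\min}|_{\SL_9(F)}\cong\int^\oplus_{\cT_3/\cT_1}\Sp(\sigma,3)^\circ\,d\mu(\sigma),
\]
where $\cT_1$ acts by twisting and $\Sp(\sigma,3)^\circ$ is an irreducible summand of the restriction of $\Sp(\sigma,3)$ to $\SL_9(F)$. Such decompositions have been studied for dual pairs, see \cite{GG}. We know of no earlier one for $\SL_9\subset E_8$ or $\SL_8\subset E_7$.

\smallskip

The shape of \eqref{E:GT} comes from the theory of Lie algebras. Gerasimov, Kharchev, Lebedev and Oblezin \cite{GKLO} extended the Gelfand-Tsetlin formulas to arbitrary diagrams, and their difference operators generate the quantized Coulomb branches of \cite{BFN}. Over $\mathbb C$, Gaiotto \cite{Ga} has proposed Hilbert spaces on which these algebras act, and the Gelfand-Tsetlin problem for principal series is studied in \cite{Ne} and \cite{An}. Over $F$ there is no Lie algebra action, and the group relations have to be proved directly. Our tools are the functional equations of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}. Reading a $\gamma$-factor as the operator which compares two mirabolic models is an idea of Gelfand and Kazhdan, see \cite{Of}. For a general choice of $v_i$ we do not decompose $R$ into irreducible representations.

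\section{Rankin-Selberg operators}

In this section we rewrite the local functional equations as identities in Hilbert spaces, and we define $X$ and $Y$. The formula \eqref{E:kernel} is derived in the appendix.

\subsection{Notation}
Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$. Let $\psi$ be a character of $F$ whose conductor is the ring of integers, and let $\nu=|\det|$. Let $U_n\subset G_n$ be the group of upper triangular unipotent matrices, with the character $\psi(u)=\psi(\sum u_{i,i+1})$. Let $e_1,\ldots,e_n$ be the standard column vectors. The mirabolic subgroup $M_n$ is the stabilizer of the row $e_n^\top$. We also need the stabilizers $M_n^\top$ of $e_n$ and $M_n'$ of $e_1$. The automorphism
\[
\iota(g)_{ij}=(-1)^{i+j}(g^{-1})_{n+1-j,\,n+1-i}
\]
preserves $U_n$ and $\psi$, exchanges $M_n$ and $M_n'$, and takes irreducible representations to their contragredients. We embed $G_{n-1}$ in the upper left corner of $G_n$. We use the self-dual measure on $F$, and $dg=|\det g|^{-n}\prod dg_{ij}$. If $h_x$ denotes any element of $G_n$ with last row $x$, then
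\begin{equation}\label{E:measure}
\int_{U_n\bs G_n}f(g)|\det g|\,dg=\int_{F^n}\int_{U_{n-1}\bs G_{n-1}}f(gh_x)\,dg\,dx.
\end{equation}
Let $\cV_n=L^2(U_n\bs G_n,\psi)$, and let $\cS_n\subset\cV_n$ be the Gelfand-Graev representation, consisting of smooth functions with compact support modulo $U_n$. The group $M_n$ acts irreducibly on $\cV_{n-1}=L^2(U_n\bs M_n,\psi)$. We denote this representation by $\tau_n$.

From now on \emph{generic} means irreducible, unitary and generic. Let $\pi$ be a generic representation of $G_n$ with Whittaker model $\cW(\pi)$. Restriction of functions to $G_{n-1}$ embeds $\cW(\pi)$ in $\cV_{n-1}$, with image containing $\cS_{n-1}$, and the induced inner product is $G_n$-invariant \cite{Be}. In particular $\pi|_{M_n}\cong\tau_n$. A product of generic representations is generic. The function $\gamma(\pi,\cdot)$ on $\cT_k$ is continuous and of absolute value one, and $\gamma(\pi,\sigma)$ is multiplicative in both variables. For $\sigma\in\cT_k$ and $\tau\in\cT_l$,
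\begin{equation}\label{E:gamma}
\gamma(\sigma,\tau)\gamma(\tau,\sigma)=\omega_\sigma(-1)^l\omega_\tau(-1)^k,\qquad \gamma(\sigma^\vee,\tau^\vee)=\gamma(\tau,\sigma).
\end{equation}
We write $\omega(a)$ for the function $\sigma\mapsto\omega_\sigma(a)$.

\subsection{Functional equations}
For $f\in\cS_k$ and $\sigma\in\cT_k$ define $f_\sigma\in\cW(\sigma)$ by
\begin{equation}\label{E:component}
\langle f_\sigma,W\rangle=\int_{U_k\bs G_k}f\,\overline W\qquad(W\in\cW(\sigma)).
\end{equation}
The Whittaker-Plancherel theorem \cite[\S2.14]{BP} says that $f\mapsto(f_\sigma)$ extends to a unitary isomorphism $\cV_k\cong\int^\oplus\sigma\,d\mu(\sigma)$, and that $f(g)=\int f_\sigma(g)\,d\mu(\sigma)$ for $f\in\cS_k$. Thus $L^\infty(\cT_k)$ acts on $\cV_k$. If $f\in\cV_k$ is smooth then, by truncation, \eqref{E:component} holds for almost all $\sigma$ provided that the integrals converge absolutely. For such smooth $f$ we put
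\[
\hat f(\sigma)=f_\sigma(1).
\]
If $W$ is fixed by an open compact subgroup $K$ then $|W(1)|\le c_K\|W\|$. So $f\mapsto\hat f$ is a bounded map $\cV_k^K\to L_k$. Restricting each $f_\sigma$ to $M_k$ gives a unitary isomorphism $\cV_k\cong L_k\otimes\tau_k$, under which $\hat f$ is the value at $1\in M_k$. It follows that the functions $\hat f$, for $f\in\cS_k$, are dense in $L_k$.

Let $m<n$. Write $n(B)=\mat1B01$ and $\bar n(C)=\mat10C1$ for block matrices of type $(m,n-m)$, and let $\fc$ be the space of matrices $C$ with zero last row. For $W\in\cW(\pi)$ define two functions on $G_m$:
\[
\kappa W(g)=|\det g|^{-\frac{n-m-1}2}W\mat g00{1_{n-m}},\qquad
\kappa'W(g)=|\det g|^{\frac{n-m-1}2}W\mat0{1_{n-m}}g0 .
\]
The image of $\kappa'$ contains $\cS_m$, as one sees by applying $\iota$ to the corresponding property of $\kappa$. A matrix multiplication gives
\begin{equation}\label{E:lower}
\kappa'(\bar n(C)W)(g)=\psi\big((Cg^{-1})_{n-m,1}\big)\,\kappa'W(g).
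\end{equation}

\begin{proposition}\label{P:FE}
Let $\pi$ be a generic representation of $G_n$ and $W\in\cW(\pi)^K$.
\begin{enumerate}
\item The functions $\kappa W$ and $\kappa'W$ are smooth vectors in $\cV_m$, of norm at most $c_K\|W\|$, and
\[
\kappa'W=\omega(-1)^{n-1}\gamma(\pi,\cdot)\int_{\fc}\kappa(\bar n(C)W)\,dC.
\]
The integrand vanishes outside a compact set depending only on $K$.
\item Let $\pi$ be tempered, $\Phi\in C_c^\infty(F^n)$ and $\Phi^*(y)=\int\Phi(x)\psi(xy)\,dx$. Then
\[
W(g)\Phi(e_n^\top g)|\det g|^{1/2}\quad\text{and}\quad W(g)\Phi^*(g^{-1}e_1)|\det g|^{-1/2}
\]
are smooth vectors in $\cV_n$ of norm $\|W\|\|\Phi\|$. The second is obtained from the first by applying $\omega(-1)^{n-1}\gamma(\pi,\cdot)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The norms are computed from \eqref{E:measure} and its image under $\iota$, and the support statement is \cite[2.6]{JPSS}. Now pair both sides with $\overline{W'}$, where $W'\in\cW(\sigma)$ and $\sigma$ is tempered. The integrals converge absolutely. The resulting identities are the functional equations \cite[2.7]{JPSS} at $s=1/2$, with $j=n-m-1$ in (1), after the substitution $g\mapsto w\,(g^\top)^{-1}$ on the dual side. Here $w$ is the antidiagonal permutation matrix.
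\end{proof}

When $m=n-1$ we obtain two unitary isomorphisms $\kappa,\kappa':\pi\to\cV_{n-1}$, related by
\begin{equation}\label{E:two}
\kappa'=\omega(-1)^{n-1}\gamma(\pi,\cdot)\,\kappa.
\end{equation}
The action of $M_n$ in the first model does not depend on $\pi$. By \eqref{E:lower}, the same is true of the action of $M_n^\top$ in the second. We also see that the inner product on $\cW(\pi)$ can be computed on $M_n'$ in place of $M_n$.

\subsection{The operators $X$ and $Y$}
The function $(g^{-1})_{k1}$ on $G_k$ is invariant under $U_k$ on the left and $M_k$ on the right. So multiplication by $\psi(-u(g^{-1})_{k1})$ on $\cV_k\cong L_k\otimes\tau_k$ commutes with $M_k$. Since $\tau_k$ is irreducible, this operator has the form $Y(u)\otimes1$. Likewise, after restricting each $f_\sigma$ to $M_k'$, multiplication by $\psi(ug_{k1})$ has the form $X(u)\otimes1$. This defines continuous unitary representations $X$ and $Y$ of $F$ on $L_k$.

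\begin{lemma}\label{L:XY}
\begin{enumerate}
\item If $f\in\cV_k$ and $f'=\psi(ug_{k1})f$ are both smooth, then $\widehat{f'}=X(u)\hat f$. The same holds for $\psi(-u(g^{-1})_{k1})$ and $Y(u)$.
\item The involution $\sigma\mapsto\sigma^\vee$ conjugates $Y(u)$ to $X((-1)^ku)$.
\item Conjugation by $\omega(a)$ takes $X(u)$ to $X(au)$ and $Y(u)$ to $Y(u/a)$. Both $X$ and $Y$ commute with the translations $\sigma\mapsto\sigma\otimes\chi$, for $\chi\in\cT_1$.
\item $X$ has no non-zero fixed vector, and a function in $L^\infty(\cT_k)$ which commutes with $X$ is constant. The same holds for $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) evaluate at $1$, and for (2) apply $\iota$. The operators in (3) come from the center of $G_k$ and from multiplication by $\chi(\det g)$. For (4), note that $g_{k1}\neq0$ almost everywhere. A function commuting with $X$ defines an operator on $\cV_k$ which commutes with $G_k$ and with all $\psi(ug_{k1})$. These operators generate the irreducible action of $M_{k+1}$.
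\end{proof}

\section{Relations}

Here we prove the two relations behind \eqref{E:GT}, one for a vertex and one for an edge. In both cases we find a map with dense image from a space on which the relation is evident.

\subsection{Vertices}
The group $\GL_2(F)$ acts on the Whittaker coinvariants of type $(k,k)$ of any representation of $G_{2k}$. We map these coinvariants to $L_k$. The descending induction in the proof is an instance of root exchange \cite{GRS}.

\begin{proposition}\label{P:vertex}
Let $\Pi$ be a generic representation of $G_{2k}$ and $\gamma=\gamma(\Pi,\cdot)$. There is a unitary representation of $\GL_2(F)$ on $L_k$, with central character $\omega_\Pi$, such that
\[
\mat1u01\mapsto X(u),\qquad \mat10u1\mapsto\gamma^{-1}Y(u)\gamma,\qquad \mat a001\mapsto\omega(a).
\]
\end{proposition}
\begin{proof}
Embed $\GL_2(F)$ in $G_{2k}$ by scalar $k\times k$ blocks. For $W\in\cW(\Pi)$ put $\lambda(W)=\widehat{\kappa W}\in L_k$. Let $\fm_d$ be the space of $k\times k$ matrices whose $(i,j)$ entry vanishes for $j-i<d$, and let $\fc_t=\fc\cap\fm_{1-t}$. Thus $\fc_0=\fm_1$ and $\fc_{k-1}=\fc$. For $c\in F$, viewed as a scalar matrix, define
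\[
\ell^c_t(W)=\int_{\fc_t}\lambda(\bar n(c+C)W)\,dC,\qquad \ell=\ell_0^0.
\]
These integrals are finite sums. So the image of $\ell$ contains the image of $\ell^0_{k-1}$, which is dense by Proposition \ref{P:FE}. It therefore suffices to show that $\ell$ intertwines each of the listed generators with the stated unitary operator. This is clear for the center. For $\diag(a,1)$, the factor $|a|^{k(k-1)/2}$ coming from $\kappa$ cancels against the change of variables in $\fc_0$.

Assume that $BC$ and $CB$ lie in $\fm_1$, and that the first column of $B$ is $ue_1$. Put $C'=(1+CB)^{-1}C$. Then
\[
\bar n(C)n(B)=n\big(B(1+CB)^{-1}\big)\,\diag\big((1+BC)^{-1},1+CB\big)\,\bar n(C').
\]
The matrix $B(1+CB)^{-1}$ also has first column $ue_1$, so the first factor multiplies $\kappa W$ by $\psi(ug_{k1})$. Hence, by Lemma \ref{L:XY}(1),
\begin{equation}\label{E:exchange}
\lambda(\bar n(C)n(B)W)=\beta(B,C)\,X(u)\,\lambda(\bar n(C')W),\qquad\beta(B,C)=\frac{\psi(1+CB)}{\psi(1+BC)}.
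\end{equation}
Each diagonal of $C'-C=-(1+CB)^{-1}CBC$ depends only on the lower diagonals of $C$ in the two cases used below, so $C\mapsto C'$ preserves measure. First take $B=u$ and $C\in\fc_0$. Then $\beta=1$, and we obtain $\ell(n(u)W)=X(u)\ell(W)$.

It remains to prove the case $t=0$ of the identity
\begin{equation}\label{E:descend}
\ell_t^c=\gamma^{-1}Y(c)\gamma\circ\ell_t^0 .
\end{equation}
For $t=k-1$ this follows from Proposition \ref{P:FE}(1) and \eqref{E:lower}, since the scalar matrix $c$ has last row $ce_k^\top$; the sign is removed by conjugation by $\omega(-1)$. Assume \eqref{E:descend} for $t+1$. Take $B\in\fm_{t+1}$ and $C\in c+\fc_{t+1}$ in \eqref{E:exchange}. Then $u=0$ and $C'-C\in\fc_t$, while $\beta(B,C)$ depends only on the class of $C-c$ modulo $\fc_t$. Integration gives
\[
\ell^c_{t+1}(n(B)W)=\int_{\fc_{t+1}/\fc_t}\beta(B,C)\,\ell_t^c(\bar n(C)W)\,dC.
\]
Put $b_j=B_{j,j+t+1}$ and $c_j=C_{j+t,j}$ for $1\le j<k-t$, and $c_{k-t}=0$. The $c_j$ are coordinates on $\fc_{t+1}/\fc_t$, and
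\[
\beta(B,C)=\psi\Big(\sum_jb_j(c_j-c_{j+1})\Big).
\]
This pairing is non-degenerate. So Fourier inversion in $B$ gives \eqref{E:descend} for $t$.
\end{proof}

\subsection{Edges}
We say that two one-parameter groups $p(u)$ and $p'(v)$ form a \emph{Heisenberg pair} if their commutator depends only on $uv$ and commutes with both groups.

\begin{proposition}\label{P:edge}
Let $k,l\ge1$, and let $\gamma=\gamma(\sigma,\tau)$ act on $L_k\otimes L_l$. Indicate by a subscript the factor on which an operator acts. Then $(Y_k,\gamma^{-1}Y_l\gamma)$ and $(X_k,\gamma X_l\gamma^{-1})$ are Heisenberg pairs.
\end{proposition}
\begin{proof}
By \eqref{E:gamma} and Lemma \ref{L:XY}(2),(3), it suffices to treat the first pair, and we may assume $k\ge l$. We shall construct a space $\cS$ with a Heisenberg pair $(D_u,S_v)$, and two maps $\cP,\cQ:\cS\to L_k\otimes L_l$ with dense image, such that
\[
\cP=\omega_\tau(-1)^{k-1}\gamma\,\cQ,\qquad\cP S_v=Y_l(-v)\cP,\qquad\cQ D_u=Y_k(u)\cQ .
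\]
This clearly implies the proposition.

Assume first that $k>l$. Let $\cS=\cS_k$, and let $\cP f(\sigma,\cdot)$ and $\cQ f(\sigma,\cdot)$ be the transforms of
\[
\kappa'f_\sigma\quad\text{and}\quad\int_\fc\kappa(\bar n(C)f_\sigma)\,dC,
\]
which are vectors in $\cV_l$. Let $D_u$ be multiplication by $\psi(-u(g^{-1})_{k1})$, and $S_v$ right translation by the elementary matrix $1+vE_{kl}$. Their commutator is multiplication by $\psi(\pm uv(g^{-1})_{l1})$, which commutes with both. The first identity is Proposition \ref{P:FE}(1), and the second is \eqref{E:lower}. For the third, observe that $\cQ f$ is computed from the $L_k$-valued function $m\mapsto(\sigma\mapsto f_\sigma(m))$ on $M_k$ by operations in the variable $m$ alone. Replacing $f$ by $D_uf$ applies $Y_k(u)$ to each value of this function.

Now assume that $k=l$. Let $\cS=\cS_k\otimes C_c^\infty(F^k)$, a space of functions of $(g,x)$. Let $\cQ(f\otimes\Phi)(\sigma,\cdot)$ and $\cP(f\otimes\Phi)(\sigma,\cdot)$ be the transforms of the first and second vector in Proposition \ref{P:FE}(2), with $W=f_\sigma$. Let $D_u$ be multiplication by $\psi(-uxg^{-1}e_1)$, and $S_v$ the substitution $x\mapsto x-ve_k^\top$. The commutator is multiplication by $\psi(\pm uv(g^{-1})_{k1})$, which commutes with both. The first identity is Proposition \ref{P:FE}(2). The second holds because $S_v$ multiplies $\Phi^*(y)$ by $\psi(vy_k)$. For the third, fix $h\in G_k$. The value at $h$ of the first vector involves only the function $g\mapsto f(gh)\Phi(e_k^\top h)$. On it $D_u$ acts by
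\[
\psi\big(-u\,e_k^\top h(gh)^{-1}e_1\big)=\psi\big(-u(g^{-1})_{k1}\big),
\]
and Lemma \ref{L:XY}(1) applies.

Finally, let $\varphi$ be orthogonal to $\cP(\cS)$. The Bernstein center of $G_k$ acts on $\cS$ and separates the points of $\cT_k$, and $\cS$ has countable dimension. By the Stone-Weierstrass theorem, for almost all $\sigma$ the function $\varphi(\sigma,\cdot)$ is orthogonal to $\cP f(\sigma,\cdot)$ for every $f\in\cS$. The vectors in $\cV_l$ which define these functions span a space containing $\cS_l$, because Whittaker functions can be prescribed arbitrarily on compact subsets of $M_k'$, modulo $U_k$, and made to vanish elsewhere on $M_k'$. Hence $\varphi=0$.
\end{proof}

\section{Representations attached to quivers}

Let $Q$, $v_i$, $w_i$, $\pi_i$ and $H$ be as in the introduction, where $Q$ has no multiple edges. Let $G_Q$ be the split simply connected group over $F$ with diagram $Q$. In the affine case this is the Kac-Moody group of Tits \cite{Ti}. Each vertex gives a homomorphism $\SL_2(F)\to G_Q$. This section is devoted to the following result.

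\begin{theorem}\label{T:quiver}
There is a unique unitary representation $R$ of $G_Q$ on $H$ in which the matrices $\mat1u01$ and $\mat10u1$ at the vertex $i$ act by the operators $x_i(u)$ and $y_i(u)$ of \eqref{E:GT}.
\end{theorem}

We use the Curtis-Tits theorem, which holds for Kac-Moody groups by \cite{AM}. It says that a homomorphism from $G_Q$ is the same as a homomorphism from $\SL_2(F)$ for each vertex, such that those for non-adjacent vertices commute, and those for adjacent vertices extend to $\SL_3(F)$ from its two standard subgroups.

\subsection{A presentation of $\SL_3$}

\begin{lemma}\label{L:SL3}
Suppose that we are given two homomorphisms from $\SL_2(F)$ to a group. Let $x_i(u)$, $y_i(u)$, $h_i(a)$, for $i=1,2$, be the images of the unipotent matrices and of $\diag(a,a^{-1})$. Assume that, for $i\ne j$,
\begin{enumerate}
\item conjugation by $h_i(a)$ takes $x_j(u)$ to $x_j(u/a)$ and $y_j(u)$ to $y_j(au)$;
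\item $x_i$ commutes with $y_j$;
\item $(x_1,x_2)$ and $(y_1,y_2)$ are Heisenberg pairs.
\end{enumerate}
Then the two homomorphisms extend to $\SL_3(F)$.
\end{lemma}
\begin{proof}
Write $x_{12},x_{21},x_{23},x_{32}$ for $x_1,y_1,x_2,y_2$. Define $x_{13}(uv)=[x_{12}(u),x_{23}(v)]$ and $x_{31}(uv)=[x_{32}(u),x_{21}(v)]$. By (3), $e(a,b)=x_{13}(a)x_{23}(b)$ is a homomorphism on $F^2$. By (2) there is a unique map $e'$ on the non-zero vectors of $F^2$ which is equivariant for the first $\SL_2(F)$ and satisfies $e'(0,1)=x_{23}(1)$. Conjugation by $h_1$ and $x_1$ shows that $e'(a,b)=e(a,b)$ if $b\ne0$. Thus $e'(\xi+\xi')=e'(\xi)e'(\xi')$ if the second coordinates of $\xi$, $\xi'$ and $\xi+\xi'$ are non-zero. By equivariance this holds whenever the three vectors are non-zero. Hence $e'=e$, which gives the commutator relations among $x_{12},x_{21},x_{13},x_{23}$. Exchanging the two indices, or the letters $x$ and $y$, gives all the other commutator relations for non-opposite roots. Since $h_1$ is multiplicative, we have verified Steinberg's presentation of $\SL_3(F)$ \cite[\S6]{St}.
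\end{proof}

\subsection{Proof of Theorem \ref{T:quiver}}
Fix a vertex $i$ and freeze all variables other than $\sigma_i$. The product $\Pi_i$ of $\pi_i$ and of the $\sigma_j$, for $j\sim i$, is a generic representation of $G_{2v_i}$, and $A_iB_i=\gamma(\Pi_i,\sigma_i)$. By Proposition \ref{P:vertex}, conjugated by $A_i$, the operators $x_i$ and $y_i$ define a representation of $\SL_2(F)$, with
\begin{equation}\label{E:torus}
h_i(a)=\omega_{\sigma_i}(a)^2\,\omega_{\pi_i}(a)^{-1}\prod_{j\sim i}\omega_{\sigma_j}(a)^{-1}.
\end{equation}
The operators at non-adjacent vertices commute, since neither involves the variable on which the other acts.

Now let $j\to i$ be an edge. Freeze the remaining variables and put $\gamma=\gamma(\sigma_j,\sigma_i)$. By \eqref{E:gamma}, the four groups are
\[
x_i=X_i,\qquad x_j=\gamma^{-1}X_j\gamma,\qquad y_i=\gamma^{-1}Y_i\gamma,\qquad y_j=Y_j,
\]
up to a sign in the parameter of $x_j$, and up to conjugation of each by a function of its own variable. For any two groups at different vertices, these last conjugations can be removed simultaneously. So $x_i$ commutes with $y_j$, and $x_j$ commutes with $y_i$. Proposition \ref{P:edge} gives condition (3) of Lemma \ref{L:SL3}, and condition (1) follows from \eqref{E:torus} and Lemma \ref{L:XY}(3). Thus $R$ exists. Every root subgroup acts continuously. So, by the big cell, $R$ is continuous on the group of every subdiagram of finite type. \qed

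\subsection{Complements}\label{S:complements}
We record three properties of $R$.

First, let $d_i(a)$ be multiplication by $\omega_{\sigma_i}(a)$. Conjugation by $d_i(a)$ takes $x_i(u)$ to $x_i(au)$ and $y_i(u)$ to $y_i(u/a)$, and it fixes the operators at the other vertices.

Second, $R$ does not depend on the orientation, up to isomorphism. Indeed, by \eqref{E:gamma}, conjugation by $\gamma(\sigma_j,\sigma_i)\omega_{\sigma_j}(-1)^{v_i}$ reverses the edge $j\to i$.

Third, deleting a vertex $j$ amounts to freezing its variable:
\begin{equation}\label{E:delete}
R|_{G_{Q\setminus j}}\cong\int^\oplus_{\cT_{v_j}}R_j(\sigma)\,d\mu(\sigma).
\end{equation}
Here $R_j(\sigma)$ is the representation attached to $Q\setminus j$, with $\pi_i$ replaced by $\pi_i\times\sigma$ for the neighbors $i$ of $j$. If $Q\setminus j$ is disconnected, we take the tensor product over its components.

\section{The unitary dual of $\GL_n$}

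We first recall results of Bernstein \cite{Be} and Tadi\'c \cite{Ta}. For a unitary discrete series representation $\delta$, let $\Sp(\delta,m)$ be the Langlands quotient of $\nu^{(m-1)/2}\delta\times\cdots\times\nu^{(1-m)/2}\delta$. If $\rho=\prod\nu^{a_i}\delta_i$ is generic, put $\Sp(\rho,m)=\prod\nu^{a_i}\Sp(\delta_i,m)$. A product of irreducible unitary representations is irreducible, and every irreducible unitary representation of $G_n$ is uniquely of the form $\pi=\prod_{m\ge1}\Sp(\rho_m,m)$, with $\rho_m$ generic. Let $d$ be the sum of the degrees of the $\rho_m$, and let $\pi^-=\prod\Sp(\rho_m,m-1)$. This is the highest derivative of $\pi$, twisted by $\nu^{1/2}$. The restrictions of $\pi$ to $M_n$ and to $M_n^\top$ are irreducible, and
\begin{equation}\label{E:Bernstein}
\pi|_{M_n}\cong\pi^-\times\tau_d,\qquad\pi|_{G_{n-1}}\cong\int^\oplus_{\cT_{d-1}}\pi^-\times\sigma\,d\mu(\sigma).
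\end{equation}
The first product is unitary induction from the stabilizer of $F^{n-d}$ in $M_n$, as in \cite[\S4]{BZ}.

Let $Q$ be the chain $1\leftarrow2\leftarrow\cdots\leftarrow n-1$, and assume that $v_1=1$. We extend $R$ from $\SL_n(F)$ to $G_n$ by letting $\diag(a,1,\ldots,1)$ act by $d_1(a)$.

\begin{theorem}\label{T:GL}
We have $R\cong\prod_{i=1}^{n-1}\Sp(\pi_i,n-i)$. Every irreducible unitary representation of $G_n$ which is not a character arises in this way.
\end{theorem}

The second statement follows from the first. Indeed, given $w_i\geq0$ with $\sum(n-i)w_i=n$, the sequence $v_i=i-\sum_{j<i}(i-j)w_j$ is concave, with $v_0=v_n=0$ and $v_1=1$, so it is positive for $0<i<n$. For generic representations the first statement is a direct computation. In general, the restriction to $G_{n-1}$ determines all factors of $R$ except the generic one. We then find this factor by varying $\pi_{n-1}$ and comparing $M_n$ with $M_n^\top$.

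\subsection{Generic representations}\label{S:generic}
Assume that $w_i=0$ for $i<n-1$. Then $v_i=i$, and $\pi=\pi_{n-1}$ is a generic representation of $G_n$. Repeated use of $\kappa$ gives
\[
\pi\cong\cV_{n-1}\cong L_{n-1}\otimes\cV_{n-2}\cong\cdots\cong L_{n-1}\otimes\cdots\otimes L_1=H.
\]
Put $\sigma_n=\pi$. If we freeze $\sigma_{k+1},\ldots,\sigma_{n-1}$, then $G_{k+1}$ acts on $L_k\otimes\cdots\otimes L_1\cong\cV_k$ through the model $\kappa$ of $\sigma_{k+1}$.

The matrix $1+uE_{k,k+1}$ acts on $\cV_k$ by $\psi(ug_{kk})$. Under $\kappa':\cV_k\to L_k\otimes\cV_{k-1}$ this operator becomes $X_k(u)\otimes1$, since $\mat01g0e_k=e_1$. By \eqref{E:two} and \eqref{E:gamma}, its action on $H$ is
\[
\gamma(\sigma_k,\sigma_{k-1})^{-1}X_k(u)\gamma(\sigma_k,\sigma_{k-1})=x_k((-1)^{k-1}u).
\]
By \eqref{E:lower}, the matrix $1+uE_{k+1,k}$ acts by $Y_k(-u)$ in the model $\kappa'$ of $\sigma_{k+1}$. By \eqref{E:two}, its action on $H$ is $y_k((-1)^{k-1}u)$. Finally, $G_1$ acts by $\sigma_1$. The signs are removed by conjugation by $\prod d_k((-1)^{k-1})$. So $R\cong\pi$.

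\subsection{Changing the generic factor}
Let $\pi$ and $\pi'$ be irreducible unitary representations of $G_n$ with the same highest derivative, of order $k+1$. Then $\pi$ and $\pi'$ are isomorphic on $M_n$, and also on $M_n^\top$. Let $I$ and $J$ be unitary isomorphisms for these two groups. The operator $I^{-1}J$ commutes with $G_{n-1}$, so by \eqref{E:Bernstein} it is a function on $\cT_k$. By Schur's lemma this function is well defined up to a constant. We denote it by $c(\pi,\pi')$. For generic representations \eqref{E:two} gives
\begin{equation}\label{E:c}
c(\pi,\pi')=\gamma(\pi,\cdot)/\gamma(\pi',\cdot).
\end{equation}
The next lemma is a unitary version of the transfer argument of \cite[\S4.1]{CS}.

\begin{lemma}\label{L:transfer}
Let $\eta$ be an irreducible unitary representation of $G_{n-w}$, where $0<w<n$. Let $\rho$ and $\rho'$ be generic representations of $G_w$. Then
\[
c(\eta\times\rho,\eta\times\rho')=\gamma(\rho,\cdot)/\gamma(\rho',\cdot).
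\]
\end{lemma}
\begin{proof}
A representation $\rho$ of $G_w$ attaches a Hilbert space $\rho(E)$ to every $w$-dimensional vector space $E$, functorially for isomorphisms. Let $V=F^n$. Then $\eta\times\rho$ is the space of square integrable half-densities on the Grassmannian of $(n-w)$-dimensional subspaces $A\subset V$, with values in $\eta(A)\otimes\rho(V/A)$.

Fix an $M_w^\top$-isomorphism $\rho\to\rho'$. It gives an isomorphism $\rho(E)\to\rho'(E)$ for each $E$ with a chosen non-zero vector. For almost all $A$ the image of $e_n$ in $V/A$ is such a vector. Applying these isomorphisms pointwise, we obtain an $M_n^\top$-isomorphism $J_\eta:\eta\times\rho\to\eta\times\rho'$.

Let $d$ be the order of the highest derivative of $\eta$, and choose a generic representation $\xi$ of $G_d$. For almost all $A$ the functional $e_n^\top$ is non-zero on $A$. By \eqref{E:Bernstein}, we can then identify $\eta(A)$ with the space of half-densities on the set of subspaces $B\subset A\cap F^{n-1}$ of dimension $n-w-d$, with values in $\eta^-(B)\otimes\xi(A/B)$. Choosing first $B$ and then $A/B\subset V/B$, we obtain an $M_n$-isomorphism
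\[
\eta\times\rho\cong\eta^-\times\big((\xi\times\rho)|_{M_{d+w}}\big),
\]
and similarly for $\rho'$. This identification does not touch the factor $\rho(V/A)$. So it takes $J_\eta$ to the operator which applies $J_\xi$ to the space $(\xi\times\rho)(V/B)$, for every $B$. By \eqref{E:c}, $J_\xi$ is the composite of $\gamma(\rho,\cdot)/\gamma(\rho',\cdot)$ and an $M_{d+w}$-isomorphism. The latter induces an $M_n$-isomorphism, and the lemma follows.
\end{proof}

\subsection{End of the proof}
We use induction on $n$. By \S\ref{S:generic} we may assume that $w_i\ne0$ for some $i<n-1$. Put
\[
\eta=\prod_{i<n-1}\Sp(\pi_i,n-i),\qquad k=v_{n-1},\qquad w=w_{n-1}.
\]
Note that $k=\sum w_i-1\ge w$. By \eqref{E:delete} and the induction assumption,
\begin{equation}\label{E:res}
R|_{G_{n-1}}\cong\int^\oplus_{\cT_k}\eta^-\times\sigma\,d\mu(\sigma).
\end{equation}
The representations $\eta^-\times\sigma$ are irreducible and pairwise non-isomorphic. So an operator commuting with $R$ is a function of $\sigma$, and it is constant by Lemma \ref{L:XY}(4). Thus $R$ is irreducible.

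Compare \eqref{E:res} with \eqref{E:Bernstein}. For almost all $\sigma$ there is a tempered $\sigma'$ with $\eta^-\times\sigma\cong R^-\times\sigma'$, and conversely. We can choose $\sigma$ with cuspidal support disjoint from that of $R^-$. Unique factorization then shows that $R^-$ is a factor of $\eta^-$. By symmetry $R^-\cong\eta^-$. Hence
\[
R\cong\eta\times f(\pi_{n-1})
\]
for some generic representation $f(\pi_{n-1})$ of $G_w$. If $w=0$ we are done. Otherwise fix $\eta$, and regard $f$ as a map from the set of generic representations of $G_w$ to itself.

Let $R$ and $R'$ correspond to $\pi_{n-1}=\rho$ and $\pi_{n-1}=\rho'$. In \eqref{E:GT} the representation $\pi_{n-1}$ appears only in $y_{n-1}$. So the identity of $H$ is an $M_n$-isomorphism from $R$ to $R'$, while multiplication by $\gamma(\rho,\cdot)/\gamma(\rho',\cdot)$ is an $M_n^\top$-isomorphism. By Lemma \ref{L:transfer}, the function
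\[
\frac{\gamma(\rho,\sigma)\,\gamma(f(\rho'),\sigma)}{\gamma(\rho',\sigma)\,\gamma(f(\rho),\sigma)}
\]
is constant almost everywhere on $\cT_k$, hence everywhere by continuity. Let $\tau$ be a unitary cuspidal representation of degree at most $w$. Take $\sigma=\nu^{it}\tau\times\sigma_0$ with $\sigma_0$ fixed. We find that the corresponding quotient of the rational functions $\gamma(s,\,\cdot\times\tau^\vee,\psi)$ is constant.

Let $m_\rho$ be the multiplicity function of the cuspidal support of $\rho$. The order of vanishing of $\gamma(s,\rho\times\tau^\vee,\psi)$ at $s$ is $m_\rho(\nu^{-s}\tau)-m_\rho(\nu^{1-s}\tau)$. So the finitely supported function $m_\rho-m_{f(\rho)}-m_{\rho'}+m_{f(\rho')}$ is invariant under twisting by $\nu$, and must vanish. In other words $D=m_{f(\rho)}-m_\rho$ does not depend on $\rho$. Choosing $\rho$ with cuspidal support outside the support of $D$, we see that $D\ge0$. Since $\rho$ and $f(\rho)$ have the same degree, $D=0$. A generic representation is determined by its cuspidal support, so $f(\rho)=\rho$. This proves Theorem \ref{T:GL}. \qed

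\subsection{A converse theorem}
Let $n\ge2$. Let $\Gamma$ be a measurable function on $\cT_{n-1}$ of absolute value one, and $\chi$ a unitary character of $F^\times$. For $\tau\in\cT_{n-2}$ define operators on $L_{n-1}$ by
\[
y_\tau(v)=\big(\Gamma\gamma(\tau,\cdot)\big)^{-1}Y(v)\,\Gamma\gamma(\tau,\cdot),\qquad h_\tau(a)=\omega(a)^2\chi(a)^{-1}\omega_\tau(a)^{-1}.
\]

\begin{theorem}\label{T:converse}
The following are equivalent.
\begin{enumerate}
\item There is a generic representation $\pi$ of $G_n$, with central character $\chi$, such that $\Gamma/\gamma(\pi,\cdot)$ is constant almost everywhere.
\item For all $\tau\in\cT_{n-2}$ and all $u,v\in F$ with $a=1+uv\ne0$,
\[
X(u)\,y_\tau(v)=y_\tau(v/a)\,h_\tau(a)\,X(u/a).
\]
\end{enumerate}
\end{theorem}
\begin{proof}
The relation in (2) holds in $\SL_2(F)$, so (1) implies (2) by Proposition \ref{P:vertex} with $\Pi=\pi\times\tau$. Assume (2). Together with Lemma \ref{L:XY}(3), it shows that the evident map on the big cell of $\SL_2(F)$ is multiplicative whenever a product of two elements stays in the big cell. By Weil's lemma \cite[no.~42]{We} this map extends to $\SL_2(F)$. The rest of the proof of Theorem \ref{T:quiver} uses nothing about $\gamma(\pi_i,\cdot)$ except that it has absolute value one. So \eqref{E:GT}, with $v_i=i$ and with $\Gamma$ in place of $\gamma(\pi_{n-1},\cdot)$, defines a unitary representation $\pi$ of $G_n$. The action of $M_n$ does not involve $\Gamma$, so it is $\tau_n$ by \S\ref{S:generic}. Hence $\pi$ is generic. By Theorem \ref{T:GL} it is isomorphic to the representation defined by $\gamma(\pi,\cdot)$. The isomorphism commutes with $M_n$, so it is a scalar. Therefore $\Gamma/\gamma(\pi,\cdot)$ commutes with $Y$ and is constant, and \eqref{E:torus} gives $\omega_\pi=\chi$.
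\end{proof}

\section{Minimal representations}

Let $Q$ be of type $E_6$, $E_7$ or $E_8$, and let $G=G_Q$. For a root $a$, let $N_a$ be the Heisenberg group generated by the root subgroups for the roots $b$ with $(a,b)>0$. Let $S_a$ be the simple group generated by those with $(a,b)=0$. The minimal representation $\Pi_{\min}$ of \cite{KS} is the only non-trivial irreducible unitary representation of $G$ of rank one \cite[\S5]{Sa}, see also \cite{LS}. Rank one means that $S_a$ acts through the Weil representation alone, that is, every operator commuting with $N_a$ commutes with $S_a$.

Let $\theta$ be the highest root. Let $\tilde Q$ be the affine diagram, with the additional vertex $0$, and let $\delta=\sum\delta_i\alpha_i$ be its basic imaginary root. On $Q$ take $v_i=\delta_i$. Then $w_i=0$, except at the neighbor of $0$, where $w_i=1$. There we take $\pi_i$ to be the trivial character.

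\begin{theorem}\label{T:minimal}
For these data $R\cong\Pi_{\min}$.
\end{theorem}

Let $\tilde G=G_{\tilde Q}$. For $t\in F^\times$ let $\ev_t:\tilde G\to G$ be the evaluation map. It is the identity on $G$, and it sends $x_0(u)$ to $x_{-\theta}(tu)$ and $y_0(u)$ to $x_\theta(u/t)$. For a vertex $j$ of $\tilde Q$, the group $G_j'=G_{\tilde Q\setminus j}$ is mapped by $\ev_1$ to a subgroup of maximal rank in $G$. Let $\tilde R$ be the representation of $\tilde G$ on $\tilde H$ attached to $v_i=\delta_i$, for which all $w_i$ vanish. Let $\tilde R_j(\sigma)$ be the representations of $G_j'$ in \eqref{E:delete}. Theorem \ref{T:GL} computes them in the following cases.
\[
\begin{array}{c|c|c|c}
G&\delta_j&G_j'&\tilde R_j(\sigma)\\ \hline
E_8&3&\SL_9&\Sp(\sigma,3)\\
E_7&2&\SL_8&\Sp(\sigma,4)\\
E_6&2&\SL_6\times\SL_2&\Sp(\sigma,3)\otimes\sigma\\
E_6&3&\SL_3\times\SL_3\times\SL_3&\sigma\otimes\sigma\otimes\sigma
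\end{array}
\]
The group $\cT_1$ acts on $\tilde H$ by twisting all variables at once, $T_\chi\varphi((\sigma_i))=\varphi((\sigma_i\otimes\chi^{-1}))$. By Lemma \ref{L:XY}(3) this action commutes with $\tilde G$. In particular the stabilizer of $\sigma$ in $\cT_1$, a finite group, acts on $\tilde R_j(\sigma)$.

\begin{theorem}\label{T:branching}
For every vertex $j$ of $\tilde Q$,
\[
\Pi_{\min}|_{G_j'}\cong\int^\oplus_{\cT_{\delta_j}/\cT_1}\tilde R_j(\sigma)^\circ\,d\mu(\sigma),
\]
where $\tilde R_j(\sigma)^\circ$ is an eigenspace of the stabilizer of $\sigma$. In the four cases of the table the restriction is multiplicity free. In the first two, $\tilde R_j(\sigma)^\circ$ is irreducible.
\end{theorem}

The idea is that $\tilde R$ is so far from tempered on a subgroup of type $A$ that there is no room for anything besides a Weil representation. This way of comparing rank with the decay of matrix coefficients goes back to Howe, and it is used in \cite{LS} and \cite{Sa}.

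\subsection{A Heisenberg group}
The real root subgroups $x_a$ of $\tilde G$ are permuted by the Weyl group, up to signs in the parameter. They commute if $(a,b)\ge0$, and $[x_a(u),x_b(v)]=x_{a+b}(\pm uv)$ if $(a,b)=-1$ \cite{Ti}. By Lemma \ref{L:XY}(4) they have no fixed vectors in $\tilde H$.

In $\tilde Q$ consider the chain with multiplicities
\[
1,2,3,2,1\quad(E_6),\qquad1,2,3,4,3,2\quad(E_7),\qquad1,2,3,4,5,6,4,2\quad(E_8).
\]
It defines a subgroup $\SL_N(F)$ with $N=6,7,9$. By Theorem \ref{T:GL}, the restriction of $\tilde R$ to this subgroup is a direct integral of representations $\pi$ of $G_N$ of the form $\Sp(\sigma,3)$, or $\Sp(\sigma,3)\times\chi$ for $E_7$. In each case $\pi^-=\Sp(\sigma,2)$ is not tempered, and the order $d$ of the highest derivative is at least $2$.

There is a simple root attached to the vertex $N-3$ of the chain. Its conjugates under the Weyl group of $\SL_N$ are roots $\epsilon_I$, of weight $\sum_{i\in I}\epsilon_i$, indexed by the three-element subsets $I$ of $\{1,\ldots,N\}$. We have $(\epsilon_I,\epsilon_J)=|I\cap J|-1$. Put $m=N-2$ and $\zeta=\epsilon_{N-1}-\epsilon_N$. For $i,j\le m$ consider the pairs of roots
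\[
\epsilon_i-\epsilon_N,\quad\epsilon_{N-1}-\epsilon_i\qquad\text{and}\qquad\epsilon_{\{i,j,N-1\}},\quad-\epsilon_{\{i,j,N\}}.
\]
Each pair has sum $\zeta$, and roots from different pairs have non-negative inner product. So their root subgroups generate a Heisenberg group $\cN$ with center $x_\zeta$. It is normalized by $S=\SL_m(F)$.

\begin{lemma}\label{L:small}
Every operator on $\tilde H$ which commutes with $\cN$ commutes with $S$.
\end{lemma}
\begin{proof}
The group $S$ preserves a polarization of $\cN$. So the Stone-von Neumann theorem gives
\[
\tilde H\cong L^2(F^m)\otimes L^2(\wedge^2F^m)\otimes\mathcal K,
\]
where $S$ acts linearly on $F^m$ and $\wedge^2F^m$, and by some unitary representation on $\mathcal K$. An operator commuting with $\cN$ acts only on $\mathcal K$. We must show that $S$ acts trivially on $\mathcal K$.

In the same way, using only $\cN\cap\SL_N$, every unitary representation $\pi$ of $\SL_N(F)$ without $x_\zeta$-fixed vectors is of the form $L^2(F^m)\otimes\FJ(\pi)$. The representation $\FJ(\pi)$ of $S$ is compatible with direct integrals, and $\FJ(\tilde R)=L^2(\wedge^2F^m)\otimes\mathcal K$.

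Let $\pi$ be one of the representations of $G_N$ above. By \eqref{E:Bernstein}, $\pi|_{M_N}$ is realized on functions of a non-zero row vector $(x,z)\in F^m\times F$, with values in the representation $\pi^-\times\tau_{d-1}$ of $M_{N-1}$. Trivialize it by the section $\mat{1_m}0xz$. Then $x_\zeta(u)$ acts by $\psi(uz)$, the rest of $\cN\cap\SL_N$ acts by multiplications and translations in $x$, and $S$ acts on $x$ and on the values. So $\FJ(\pi)$ is a multiple of the restriction to $S$ of
\[
\int^\oplus_{\cT_{d-2}}\pi^-\times\sigma'\,d\mu(\sigma').
\]
No $\pi^-\times\sigma'$ is tempered. Hence $\FJ(\tilde R)$ has no non-zero tempered subrepresentation.

Let $\mathcal K_1$ be the orthogonal complement of the $S$-fixed vectors in $\mathcal K$. Let $\diag(a_i)\in S$, where $|a_i|=q^{t_i}$ and $t_1\ge\cdots\ge t_m$. The matrix coefficients of functions in $C_c^\infty(\wedge^2F^m)$ at this element are $O(q^{-\frac12\sum_{i<j}|t_i+t_j|})$. By Oh's theorem \cite[Theorem 1.1]{Oh}, the matrix coefficients of smooth vectors in $\mathcal K_1$ are
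\[
O\Big(q^{-(\frac12-\varepsilon)\sum_{i\le m/2}(t_i-t_{m+1-i})}\Big)
\]
for every $\varepsilon>0$. Now
\[
\sum_{i<j}|t_i+t_j|\ \ge\ \sum_{i<j}\mathrm{sgn}(m+1-i-j)(t_i+t_j)=\sum_{i<j}(t_i-t_j)-\sum_{i\le m/2}(t_i-t_{m+1-i}).
\]
So a dense set of vectors in $L^2(\wedge^2F^m)\otimes\mathcal K_1$ has matrix coefficients in $L^{2+\varepsilon}(S)$ for every $\varepsilon>0$. This representation is therefore tempered \cite{CHH}, and $\mathcal K_1=0$.
\end{proof}

\subsection{Evaluation}

\begin{lemma}\label{L:ev}
There is a constant $c\in F^\times$ such that $\tilde R\cong\int^\oplus_{F^\times}R\circ\ev_t\,dt$, with $T_\chi$ acting on the fiber at $t$ by $\chi(ct)$.
\end{lemma}
\begin{proof}
By the spectral theorem we can write $x_a(u)=\psi(uz_a)$, where $z_a$ is an $F$-valued operator, that is, a projection valued measure on $F$. It gives no mass to $0$. We can form rational expressions in commuting operators of this kind. Put $r_a=z_{a+\delta}/z_a$.

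Let $a=\epsilon_1-\epsilon_N$. The operators $z_\zeta$ and $z_{\zeta+\delta}$ commute with $\cN$. The operators $z_a$ and $z_{a+\delta}$ commute with all root subgroups of $\cN$ except $x_{\zeta-a}(v)$, which adds to them $\pm vz_\zeta$ and $\pm vz_{\zeta+\delta}$. Hence, for a suitable sign, $\xi=z_{a+\delta}\pm z_ar_\zeta$ commutes with $\cN$. By Lemma \ref{L:small} it commutes with the diagonal torus of $S$. But this torus multiplies $\xi$ by a non-trivial character. So $\xi=0$ and $r_a=\pm r_\zeta$.

The affine Weyl group is transitive on ordered pairs of real roots with inner product $1$, and any two real roots are joined by a chain of such pairs. So all $r_a$ are equal, up to sign, to one operator $r$, which then commutes with $\tilde G$. Since $\alpha_0=\delta-\theta$, we can choose the sign of $r$ so that $x_0(u)=x_{-\theta}(ur)$. The relations of $\SL_2$ then give $y_0(u)=x_\theta(u/r)$.

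An operator commuting with $\tilde G$ and all $d_i(a)$ is a scalar. Indeed, take $j$ as in the table. The $\tilde R_j(\sigma)$ are irreducible and pairwise non-isomorphic for the general linear groups generated by $G_j'$ and the $d_i(a)$. So the operator is a function of $\sigma_j$, and Lemma \ref{L:XY}(4) applies. Conjugation by $d_i(a)$ multiplies both $T_\chi$ and $\chi(r)$ by $\chi(a)^{\delta_i}$. Therefore $T_\chi=\chi(cr)$ for some $c\in F^\times$.

Decompose $\tilde H$ under $\cT_1$. The fiber at $t$ consists of functions with $T_\chi\varphi=\chi(ct)\varphi$. Restriction to $\sigma_0=1$ identifies it with $R$ as a representation of $G$, and $r$ acts on it by $t$.
\end{proof}

\subsection{Proof of Theorems \ref{T:minimal} and \ref{T:branching}}
Write $\bar a$ for the class of a real root $a$ modulo $\delta$, viewed as a root of $G$. Each $x_a(u)$ equals $x_{\bar a}(\pm ur^e)$ for some integer $e$. Let $D$ be an operator on $H$ which commutes with $N_{\bar\zeta}$. The constant field $D$ on $\tilde H$ commutes with $r$, hence with $\cN$. By Lemma \ref{L:small} it commutes with $x_b$, where $b=\epsilon_1-\epsilon_2$. So $D$ commutes with the root subgroup $x_{\bar b}$ of $S_{\bar\zeta}$. Since $S_{\bar\zeta}$ normalizes $N_{\bar\zeta}$ and is generated by the conjugates of $x_{\bar b}$, every such $D$ commutes with $S_{\bar\zeta}$. Thus $R(S_{\bar\zeta})$ lies in the von Neumann algebra generated by $R(N_{\bar\zeta})$. This property passes to almost all irreducible components of $R$. Since $R$ has no fixed vectors, it is a multiple of $\Pi_{\min}$.

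Now fix $j$. The isomorphism \eqref{E:delete} for $\tilde R$ is compatible with twisting. So, by Lemma \ref{L:ev}, for almost all $t$ the restriction of $R\circ\ev_t$ to $G_j'$ is the integral over $\cT_{\delta_j}/\cT_1$ of the eigenspaces in $\tilde R_j(\sigma)$ on which the stabilizer of $\sigma$ acts by $\chi\mapsto\chi(ct)$. Conjugation by $d_0(a)$ replaces $t$ by $at$ and permutes the eigenspaces in the same way. So this holds for $t=1$.

In the cases of the table, $\tilde R_j(\sigma)$ is multiplicity free on $G_j'$, since restriction from $\GL_n$ to $\SL_n$ is. Different orbits of $\cT_1$ give disjoint representations. So $R|_{G_j'}$ is multiplicity free. It follows that $R\cong\Pi_{\min}$, and we also obtain the decomposition in Theorem \ref{T:branching}. Finally, in the first two cases, the $T_\chi$ with $\sigma\otimes\chi\cong\sigma$ intertwine $\tilde R_j(\sigma)$ with its twists, and these are all its self-twists. By Clifford theory they form a basis of the commutant of $G_j'$. So the eigenspaces are irreducible. \qed

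\section{Appendix}

We prove here that the operator $X(u)$ is given by \eqref{E:kernel}. Call a function on $\cT_k$ \emph{regular} if it comes from an element of the Bernstein center supported on finitely many components. These functions are dense in $L_k$.

\begin{lemma}
Every regular function is of the form $\hat f$ with $f\in\cS_k$.
\end{lemma}
\begin{proof}
The Bernstein center acts on $\cS_k$, so it suffices to find $f$ such that $\hat f$ is a non-zero constant on finitely many given components. Let $H_r$ be Rodier's open compact subgroups, with their characters $\psi_r$, as in the appendix of \cite{CS}. It is shown there that, for a suitable large $r$, every $\sigma$ in the given components has a non-zero vector $W$ transforming under $H_r$ by $\psi_r$. If $g\in G_{k-1}$ and $W(g)\ne0$, then equivariance under the last column of $H_r$ forces the last row of $g$ to be that of an element of $H_r\cap G_{k-1}$. By induction on the rows, $W|_{M_k}$ is supported on $U_k(H_r\cap M_k)$. So $W$ is unique up to a scalar, and $\|W\|^2=c|W(1)|^2$ with $c$ independent of $\sigma$. Let $f(uh)=\psi(u)\psi_r(h)$ on $U_kH_r$, and $f=0$ elsewhere. By \eqref{E:component}, $\hat f(\sigma)=c^{-1}\mathrm{vol}(U_k\bs U_kH_r)$.
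\end{proof}

\begin{proposition}
The formula \eqref{E:kernel} holds for all regular functions $\varphi$ and all $u\in F^\times$.
\end{proposition}
\begin{proof}
Write $\varphi=\hat f$, and let $f'=\psi(ug_{k1})f$. Let $K$ be a small open compact subgroup fixing $f$ and $f'$. Fix $\sigma$. Choose $W\in\cW(\sigma)$ whose restriction to $M_k'$ is supported on $U_k(K\cap M_k')$ and invariant under $K\cap M_k'$. Normalize it so that $\int_{U_k\bs M_k'}W_1\overline W=W_1(1)$ for every $K$-fixed Whittaker function $W_1$. The function
\[
I(s)=\int_{U_k\bs G_k}f'(g)\overline{W(g)}\,|\det g|^s\,dg
\]
is entire, and $I(0)=\widehat{f'}(\sigma)=X(u)\varphi(\sigma)$.

Let $\Lambda$ be a lattice containing the last rows of all elements in the support of $f$. Let $\Phi(x)=\psi(ux_1)$ on $\Lambda$, and $\Phi=0$ elsewhere. Then $f'(g)=f(g)\Phi(e_k^\top g)$. Expanding $f$ spectrally, we obtain
\[
I(s)=\int_{\cT_k}Z(s,\sigma')\,d\mu(\sigma'),\qquad Z(s,\sigma')=\int_{U_k\bs G_k}f_{\sigma'}(g)\overline{W(g)}\,\Phi(e_k^\top g)|\det g|^s\,dg,
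\]
for $\Re(s)=1$. On this line the double integral converges absolutely, by \eqref{E:measure} and the Cauchy-Schwarz inequality. The functional equation \cite[2.7]{JPSS} gives
\[
\omega_\sigma(-1)^{k-1}\gamma(s,\sigma'\times\sigma^\vee,\psi)\,Z(s,\sigma')=\int_{U_k\bs G_k}f_{\sigma'}(g)\overline{W(g)}\,\Phi^*(g^{-1}e_1)|\det g|^{s-1}\,dg.
\]
For large $\Lambda$, the function $\Phi^*$ has total mass one and is supported in an arbitrarily small neighborhood of $-ue_1$. By the image of \eqref{E:measure} under $\iota$, the right side is then an integral over the coset $(-u)^{-1}M_k'$. By the choice of $W$ it equals
\[
|u|^{-ks}\,\omega_\sigma(-u)\,\omega_{\sigma'}(-u)^{-1}\varphi(\sigma').
\]
So $|u|^{ks}I(s)$ is the integral in \eqref{E:kernel}, for $\Re(s)=1$. Since $\sigma$ and $\sigma'$ are tempered, $\gamma(s,\sigma'\times\sigma^\vee,\psi)^{-1}$ is holomorphic for $\Re(s)>0$ and continuous in $\sigma'$. The identity therefore holds in this half-plane, and we let $s$ tend to $0$.
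\end{proof}

\begin{thebibliography}{GKLO}

\bibitem[AM]{AM} P. Abramenko, B. M\"uhlherr, \emph{Pr\'esentations de certaines BN-paires jumel\'ees comme sommes amalgam\'ees}, C. R. Acad. Sci. Paris 325 (1997).

\bibitem[AGRS]{AGRS} A. Aizenbud, D. Gourevitch, S. Rallis, G. Schiffmann, \emph{Multiplicity one theorems}, Ann. of Math. 172 (2010).

\bibitem[An]{An} P. V. Antonenko, \emph{The Gelfand-Tsetlin basis for infinite-dimensional representations of $gl_n(\mathbb C)$}, arXiv:2110.07023.

\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-Archimedean case)}, Lecture Notes in Math. 1041 (1984).

\bibitem[BZ]{BZ} J. Bernstein, A. Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'Ec. Norm. Sup\'er. 10 (1977).

\bibitem[BP]{BP} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\bs\GL_n(E)$ and applications to the Ichino-Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).

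\bibitem[BFN]{BFN} A. Braverman, M. Finkelberg, H. Nakajima, \emph{Coulomb branches of $3d$ $\mathcal N=4$ quiver gauge theories and slices in the affine Grassmannian}, Adv. Theor. Math. Phys. 23 (2019).

\bibitem[Ch]{Ch} K. Y. Chan, \emph{Quotient branching law for $p$-adic $(\GL_{n+1},\GL_n)$ I: generalized Gan-Gross-Prasad relevant pairs}, arXiv:2212.05919.

\bibitem[CS]{CS} K. Y. Chan, G. Savin, \emph{A vanishing Ext-branching theorem for $(\GL_{n+1}(F),\GL_n(F))$}, Duke Math. J. 170 (2021).

\bibitem[CHH]{CHH} M. Cowling, U. Haagerup, R. Howe, \emph{Almost $L^2$ matrix coefficients}, J. Reine Angew. Math. 387 (1988).

\bibitem[Ga]{Ga} D. Gaiotto, \emph{Sphere quantization of Higgs and Coulomb branches and analytic symplectic duality}, arXiv:2307.12396.

\bibitem[GG]{GG} W. T. Gan, R. Gomez, \emph{A conjecture of Sakellaridis-Venkatesh on the unitary spectrum of spherical varieties}, arXiv:1111.6694.

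\bibitem[GL]{GL} P. G\'erardin, W.-C. W. Li, \emph{A functional equation for degree two local factors}, Canad. Math. Bull. 28 (1985).

\bibitem[GKLO]{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev, S. Oblezin, \emph{On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. 260 (2005).

\bibitem[GRS]{GRS} D. Ginzburg, S. Rallis, D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

\bibitem[HT]{HT} M. Harris, R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151 (2001).

\bibitem[He]{He} G. Henniart, \emph{Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique}, Invent. Math. 139 (2000).

\bibitem[JL]{JL} H. Jacquet, R. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114 (1970).

\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro, J. Shalika, \emph{Rankin-Selberg convolutions}, Amer. J. Math. 105 (1983).

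\bibitem[KS]{KS} D. Kazhdan, G. Savin, \emph{The smallest representation of simply laced groups}, Israel Math. Conf. Proc. 2 (1990).

\bibitem[LS]{LS} H. Y. Loke, G. Savin, \emph{Rank and matrix coefficients for simply laced groups}, J. Reine Angew. Math. 599 (2006).

\bibitem[Ne]{Ne} Yu. Neretin, \emph{Restriction of representations of $\GL(n+1,\mathbb C)$ to $\GL(n,\mathbb C)$ and action of the Lie overalgebra}, arXiv:1510.03611.

\bibitem[Of]{Of} O. Offen, \emph{A note on gamma factors for pairs}, arXiv:2603.25437.

\bibitem[Oh]{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002).

\bibitem[Sa]{Sa} H. Salmasian, \emph{Isolatedness of the minimal representation and minimal decay of exceptional groups}, arXiv:math/0505005.

\bibitem[St]{St} R. Steinberg, \emph{Lectures on Chevalley groups}, Yale University, 1968.

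\bibitem[Ta]{Ta} M. Tadi\'c, \emph{Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)}, Ann. Sci. \'Ec. Norm. Sup\'er. 19 (1986).

\bibitem[Ti]{Ti} J. Tits, \emph{Uniqueness and presentation of Kac-Moody groups over fields}, J. Algebra 105 (1987).

\bibitem[We]{We} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. 111 (1964).

\end{thebibliography}

\end{document}
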